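# Singularity formation for the Vlasov–Manev system and for Vlasov equations beyond the Coulomb threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Vlasov equation in dimension $d\ge2$ with a potential $\pm|x|^{-\gamma}$, $d-2<\gamma\le d-1$. We prove that smooth, compactly supported solutions can lose smoothness in finite time while their density and velocity support stay bounded. The data that do so are dense in the uniform norm. The result covers the Vlasov–Manev system, including subcritical data near its stable ground states, and the flat Vlasov–Poisson system.

## 1. Introduction

Let $d\ge2$, $0<b\le1$, $c_1\ne0$ and $c_2\in\mathbb R$. We study
$$
\partial_tf+v\cdot\nabla_xf+E[f]\cdot\nabla_vf=0,\qquad E[f]=\mathcal R\rho[f],\qquad \rho[f]=\int f\,dv, \tag{1}
$$
where $\mathcal R=\nabla(c_1|\nabla|^{b-2}+c_2|\nabla|^{-2})$. The leading potential is a multiple of $|x|^{-(d-2+b)}$. The case $d=3$, $b=1$ is the Vlasov–Manev system. The case $d=2$, $b=1$, $c_2=0$ is the flat Vlasov–Poisson system for thin galaxies [10].

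**Previous results.**

- For the Coulomb interaction ($b=0$), smooth compactly supported solutions are global when $d=2$ (Ukai–Okabe [11]) and $d=3$ (Pfaffelmoser [9], Lions–Perthame [8]). Katriadakis [6] recently proved this for $d=4$ in the repulsive case, and for a range of less singular interactions when $d\ge4$.
- For $b>0$, local well-posedness is known [1, 2]. So is global existence for small regular data when $d=3$ and $b<1$ [5].
- The known blow-up results [1, 2] use the virial identity. They need an attractive potential at least as singular as $|x|^{-2}$, and large potential energy.

Lemou, Méhats and Rigault [7] proved orbital stability of the subcritical Vlasov–Manev ground states. They state that global existence of classical solutions is open, and that their theorem does not exclude blow-up of a derivative of $f$. Choi and Jeong [2] record global regularity as open for $d=2$, $b>0$, and for $d=3$, $0<b<1$. We answer these questions negatively for all $0<b\le1$.

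Write $B_R$ for the open ball of radius $R$ in $\mathbb R^{2d}$.

**Theorem.** *Let $0<\alpha<b$, $0\le f_{\rm in}\in C_c^\infty(B_R)$ and $\epsilon_*>0$. There are $T_*\in(0,\epsilon_*)$ and a smooth solution $f\ge0$ of (1) on $[0,T_*)$ such that*
$$
\operatorname{supp}f(t)\subset B_R,\qquad \|f(t)-f_{\rm in}\|_{C^\alpha}<\epsilon_*\qquad(0\le t<T_*),
$$
*and*
$$
\limsup_{t\uparrow T_*}\,(T_*-t)^2\|\nabla_xE[f](t)\|_\infty>0,\qquad \limsup_{t\uparrow T_*}\|\nabla f(t)\|_\infty=\infty .
$$

There are three consequences.

1. Global regularity stops exactly at the Coulomb singularity for $d=2,3$ with either sign, and for $d=4$ in the repulsive case.
2. Every ground state of [7] is continuous and compactly supported, so it is a limit in the energy space of smooth data that blow up. The same is true of the vacuum.
3. The range $\alpha<b$ is optimal up to its endpoint, since a bound in a Hölder space of order greater than $b$ controls $\nabla E$.

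**Idea of the proof.** A hyperbolic region of the force field stretches a tiny smooth perturbation, of amplitude about $k^{-b}$, into a phase-space sheet of thickness $1/k$. We then focus the sheet on one moving point. The resulting field has a large gradient near that point. The particles that create the field cross this region quickly and are hardly affected. Particles travelling with the point see a new, much stronger hyperbolic region, and the process repeats.

The focus must be accurate to high order. We obtain this from a finite-dimensional control argument, with each generation supplying the controls for the next.

The general strategy, in which each layer amplifies a finer one, is due to Córdoba and Martínez-Zoroa [3]. It underlies recent blow-up constructions for incompressible fluids [4]. No result from those works is used here.

## 2. Preliminaries

All solutions will be supported in $B_R$, so we may cut off the interaction potential at distances greater than $4R$. Then $\mathcal R$ has a smooth symbol of order $b-1$, equal to $ic_1\xi|\xi|^{b-2}+O(|\xi|^{-1})$ for large $\xi$. It is bounded on $L^q$ for $1<q<\infty$. Its Littlewood–Paley pieces satisfy
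$$
|\Delta_\lambda\mathcal R\rho|\le C\lambda^{b-1}\mathcal M\rho\qquad(\lambda\ge1), \tag{2}
$$
where $\mathcal M$ is the maximal function.

We use the standard local theory given by the $H^m$ energy method (see [2]). Smooth compactly supported data have unique smooth solutions in both time directions. These depend continuously on the data, and continue while their support and $C^3$ norm stay bounded.

**Lemma 1.** *Let $f$ solve (1) on an interval of length at most $1$, with support in $B_R$ and $\|f\|_{C^3}\le A$, where $A\ge2$. Suppose that, along trajectories in $\operatorname{supp}\nabla f$, the linearized flow between any two times has norm at most $A$. Then for every $m$ and $t'$,*
$$
\sup_t\|f(t)\|_{H^m}\le A^{C_m}\big(1+\|f(t')\|_{H^m}\big).
$$

*Proof.* Let $H_m$ denote the left side, with $m\ge4$. The tensor $\nabla^mf$ is transported by the linearized flow, with source $\sum_{l=2}^m\nabla^lE*\nabla^{m+1-l}f$. The Moser product inequality gives
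$$
H_m\le C A^{m+1}\big(\|f(t')\|_{H^m}+H_{m-1}+\|\rho\|_{L^2_tH^m_x}\big).
$$

The averaging lemma [2, Lemma 2.1] states the following. If $(\partial_t+v\cdot\nabla_x)h=h_0+\operatorname{div}_vh_1$, with bounded velocity supports, then $\|\int h\,dv\|_{H^{1/4}_{t,x}}\le C\|(h,h_0,h_1)\|_{L^2}$. Apply it to $h=\nabla_x^mf$, extended by free transport and cut off in time. This gives $\|\rho\|_{L^2H^{m+1/4}}\le CAH_m$.

By interpolation with $L^2$, both $H_{m-1}$ and $\|\rho\|_{L^2H^m}$ are at most $CA(1+H_m)^{\vartheta}$ for some $\vartheta<1$. Young's inequality concludes the proof. ∎

**Parameters.** Set
$$
c=\tfrac1{30},\qquad 1-\tfrac1{q_0}=\tfrac b4,\qquad q_1=\tfrac{28(d+1)}c,\qquad \gamma_q=\tfrac{c\min(1,q-1)}q .
$$
Fix an odd integer $N$ with $2/N<b-\alpha$ and $100/N\le b\gamma_q$ for $q=q_0,q_1$. Let $\varepsilon\le c/(100dN)$ be a negative power of $2$, and put $M=M(\varepsilon)=\lceil3N/\varepsilon\rceil+1$.

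For large $k$ put $k^+=\exp\exp\sqrt{\log k}$, and define $K$ by $K^+=k$. At *level* $(k,\varepsilon)$ set
$$
L=(\log k)^{1/3},\quad T=(1-6\varepsilon)\log k,\quad \tau=k^{-\varepsilon},\quad \ell=\tau^2,\quad \eta=\tau^{1/20},\quad \delta=k^{-b+2/N}.
$$
A superscript $+$ refers to the level $(k^+,\varepsilon^+)$, where $\varepsilon^+\in\{\varepsilon,\varepsilon/2\}$. For each fixed $C$,
$$
T=K^{o(1)},\qquad K,\ e^{CL},\ T^+=k^{o(1)},\qquad e^{CL}+\log k=o(L^+). \tag{3}
$$

We write $A\lesssim B$, or $A=\tilde O(B)$, if $|A|\le k^{o(1)}B$. Here $k\to\infty$ with $\varepsilon$ and the order of differentiation fixed, uniformly over the objects considered. A function is *tame* if it and each of its derivatives are $\lesssim1$. It is *negligible* if they are $O(k^{-l})$ for every $l$. We always take $k$ large depending on $\varepsilon$.

Finally, $\chi$ is a smooth radial cutoff, equal to $1$ on the unit ball and supported in the ball of radius $2$.

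## 3. Lenses

Write $x=(y,z)$ and $v=(p,\zeta)$ in $\mathbb R\times\mathbb R^{d-1}$, and $z=(z_1,z_\perp)$. Let $e_y$ and $e_1$ be the unit vectors in the $y$ and $z_1$ directions. When $d=2$, statements about $z_\perp$ are vacuous.

### 3.1. The model

Let
$$
\psi(p)=\int_0^p\frac{\sigma^{N-1}}{1-\sigma^2}\,d\sigma,\qquad \Sigma^0(s,p)=sp-\psi(p)\qquad(|p|<1).
$$
Define a smooth function $u(s,y)$ for $-T\le s<0$ as follows.

- For $s\le-3$, $u=\vartheta(s+T)\tanh y$, where $\vartheta$ increases from $0$ to $1$ on $[1,2]$.
- For $s\ge-2$, $u$ is the solution of $y=\Sigma^0(s,u)$.
- On $[-3,-2]$, $u$ is a fixed smooth convex combination of these two expressions.

The force $F=u_s+uu_y$ has bounded derivatives of all orders, uniformly in $T$, and vanishes unless $-T+1\le s\le-2$. Its flow preserves the graph $p=u(s,y)$. It stretches this graph near $y=0$ and then focuses it at $s=0$. Put
$$
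\Pi^{\rm mod}(s,y)=\chi(y/T^2)\int_0^yF(s,y')\,dy'.
$$

Now let $E(t,x)$ be a smooth gradient field, and let $\Lambda\in[T^2,K^{1/2}]$. Let $X(t)$ be a polynomial curve of degree at most $M$, with coefficients bounded by $L$ and $X(0)=0$. Put
$$
V=X'(0),\qquad t_\flat=-T/\Lambda,\qquad U=K/(\Lambda L).
$$
The *lens variables* of a physical point $(t,x,v)$ are
$$
\big(\Lambda t,\ K(x-X(t)),\ K\Lambda^{-1}(v-X'(t))\big).
$$
We denote them by $(s,x,v)$ and also use $r=Us$. Passing between physical and lens variables costs only factors $k^{o(1)}$. In lens variables the force is
$$
\mathbb F(s,x)=K\Lambda^{-2}\big(E(t,X(t)+x/K)-X''(t)\big).
$$
Our first condition, with a large constant $C_0=C_0(N,d)$, is:

**(L1)** The error $\mathfrak e=\mathbb F-Fe_y$ satisfies $\|\mathfrak e(s)\|_{C^{N+4}(|x|\le T^2)}\le T^{-C_0}$ for $-T\le s\le0$.

Cut off the potential of $\mathfrak e$ outside $|x|\le T^2/2$, so that $\mathfrak e$ is small everywhere. Label each trajectory by the values at $s=-T$ of
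$$
\theta=p,\qquad \omega=(z+T\zeta,\zeta),\qquad y_\flat=y .
$$
We use only trajectories with $|\theta|\le\ell$, $|y_\flat|\le3$ and $\omega$ bounded. By the next lemma they have bounded velocity. They therefore stay in $|x|\le C_\varepsilon T$ and do not see the cutoff.

**Lemma 2.** *Assume (L1). For $|\theta|\le\ell$, the level sets of $\theta$ are described by two charts:*

- *$p=P(s,\theta,y,z,\zeta)$, for $s\le-2$, and also for $-2\le s\le0$ where $|p|\ge1/8$;*
- *$y=\Sigma(s,\theta,z,p,\zeta)$, for $-2\le s\le0$ where $|p|\le1/2$.*

*Let $J=P_\theta$ or $J=\Sigma_\theta$, respectively. Then the following hold.*

*(i) Suppose $\|\mathfrak e\|_{C^{m+1}_x}\le\mu\le T^{-C(m)}$. At fixed $(s,\theta)$, the functions $P-u$ (for $s\le-2$), $\Sigma-\Sigma^0$ and $\omega-(z-s\zeta,\zeta)$ are $O(T^{C(m)}(\mu+|\theta|))$ in $C^m$.*

*(ii) $C^{-1}e^{-T}\le|J|\le C$. In the second chart, $|J|\le Ce^{-T}$ and $|y_\flat|\le1$.*

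*(iii) If $E$ is tame, then $P$, $\Sigma$, the labels and $\log|J|$ are tame in the chart coordinates, on the trajectories just described.*

We fix $C_0$ so that the errors in (i) are $O(T^{-2})$ for $m=N+3$.

*Proof.* For $s\le-2$, the function $\varphi=P-u$ satisfies
$$
\mathcal D\varphi+u_y\varphi=\mathfrak e_y,\qquad \varphi|_{s=-T}=\theta,\qquad 
\mathcal D=\partial_s+P\partial_y+\zeta\cdot\nabla_z+\mathfrak e_z\cdot\nabla_\zeta .
$$
Differentiate with the fields $T^{-1}\partial_\theta$, $\partial_y$, $T\nabla_z$ and $\nabla_\zeta$. Assume, as a bootstrap, that these first derivatives of $\varphi$ are $O(1/T)$. The equations for derivatives of order $m$ then contain three kinds of terms:

- a diagonal damping term, whose coefficient is a nonnegative multiple of $u_y$;
- other terms of order $m$, with coefficients $O(1/T)$;
- a source polynomial in $T$, in derivatives of $u$ and $\mathfrak e$, and in lower derivatives of $\varphi$.

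Since $u_y\ge0$ for $s\le-3$, Gronwall's inequality loses only a constant. Induction on $m$ gives tameness. If no $\theta$ derivative is taken, each source term contains a factor from $\mathfrak e$ or $\varphi$, which gives (i). Also $\mathcal D\log P_\theta=-P_y$, so $P_\theta\le C$. This closes the bootstrap.

The functions $\omega-(z-s\zeta,\zeta)$, $y_\flat-y$ and $\log P_\theta$ vanish at $s=-T$. Their $\mathcal D$-derivatives are $(s\mathfrak e_z,-\mathfrak e_z)$, $-P$ and $-P_y$, so the same argument applies to them.

For $s\le-3$ we have $P_y\le1+O(T^{-2})$, which gives $P_\theta\ge C^{-1}e^{-T}$. If $y(-2)$ is bounded, solving $\dot y=P$ backwards gives $|y(s)|\le C(e^s+T^{-2})$. Hence $\int P_y\,ds=T+O(1)$ on such trajectories.

On $[-2,0]$ the flow is a uniformly small perturbation of free flow, and free flow carries the model graph to $y=\Sigma^0(s,p)$. The inverse function theorem gives both charts and their estimates. In either chart, Liouville measure is $|J|$ times coordinate measure. So $|J|$ changes along the flow by a tame factor bounded above and below. ∎

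From now on $\Sigma$ is evaluated at $\theta=0$ unless stated otherwise. It satisfies
$$
\Sigma_s+\zeta\cdot\nabla_z\Sigma+\mathbb F\cdot\nabla_v\Sigma=p. \tag{4}
$$

### 3.2. Focusing on a moving point

Let $X^+(t)$ be the degree $M$ Taylor polynomial at $t=0$ of the trajectory of $E$ through $(0,V^+)$, where $V^+=V+e_1/L$. In lens variables write it as $x^+(s)=(y^+,z^+)(s)$. Thus $\dot x^+(0)=Ue_1$.

Let $\beta\in[K^{-1/(4d)},T^{-C_0}]$. For $j$ in the finite set
$$
\mathcal G=\{0\}\cup\{1,\dots,M(\varepsilon/2)+2\}^{d-1},
$$
put $p_j=\beta j_1+\sum_{l\ge2}\beta^lj_l^2$ and $v_j=(p_j,j)$. The $j$-th *base point* is $(s,z,v)=(0,0,v_j)$.

**(L2)** For each $j\in\mathcal G$, the function
$$
(r,v)\mapsto\Sigma\big(r/U,z^+(r/U),v\big)-y^+(r/U)+\psi(p-p_j)
$$
has zero $M$-jet at $(0,v_j)$. Moreover, at the base point, $\Sigma_{z_l}=\beta^lj_l$ for $l\ge2$, and the symmetric part of $\nabla_{z_\perp}\nabla_{\zeta_\perp}\Sigma$ is $\beta\,\mathrm{Id}$.

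A *lens of level* $(k,\varepsilon)$ is a tame field $E$, together with $X,\Lambda,\beta$, satisfying (L1) and (L2).

We next show that (L2) can be arranged. Add a potential $\Pi$, supported in $-2<s<-1$, to the model. By (4), the first variation of $\Sigma$ at $s=0$ is
$$
\dot\Sigma(z,p,\zeta)=\int\partial_y\Pi\big(s,sp-\psi(p),z+s\zeta\big)\,(\psi'(p)-s)\,ds. \tag{5}
$$
Let $\mathcal J_j\dot\Sigma$ collect the following Taylor coefficients at $(z,p,\zeta)=(0,0,j)$: the $M$-jet restricted to $z_\perp=0$, the gradient in $z_\perp$, and the symmetric part of $\nabla_{z_\perp}\nabla_{\zeta_\perp}\dot\Sigma$. These depend only on the spatial Taylor polynomial $Q_j(s,\cdot)$ of $\Pi$ of degree $M+1$ at $(0,sj)$.

*The map $Q_j\mapsto\mathcal J_j\dot\Sigma$ is onto.* Take $\partial_yQ_j=\phi(s)H(y,z)$, with $H$ homogeneous and $\phi\in C_c^\infty(-2,-1)$. Put $\hat\zeta=\zeta-j$. The lowest-order part of (5) is
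$$
-\int s\phi(s)\,H(sp,z+s\hat\zeta)\,ds.
$$
By choosing the moments of $\phi$, we can isolate the coefficient of any power of $s$ in $H(sp,z+s\hat\zeta)$. On $z_\perp=0$ this yields every monomial in $(z_1,p,\hat\zeta)$. The choices $H=z_l$ and $H=z_lz_{l'}$, with $l,l'\ge2$, yield $z_l$ and $z_l\hat\zeta_{l'}+z_{l'}\hat\zeta_l$. Induction on the degree proves the claim.

Fix a linear right inverse $a\mapsto(Q_j^a)_{j\in\mathcal G}$, depending only on $\varepsilon$. A *control* is a family of potentials $\Pi^a$ with three properties:

- it is linear in $a$ and supported in $-2<s<-1$;
- its Taylor polynomial at $(0,sj)$ is $Q_j^a$;
- each of its derivatives is bounded by $K^{o(1)}|a|$.

**Lemma 3 (tuning).** *Let $\beta=K^{-\gamma}$ with $0<\gamma\le1/(4d)$ fixed, and let $\Pi^a$ be a control. Let $E^a$, $|a|\le\beta^{1/2}$, be a continuous family of smooth gradient fields. Suppose that each $(r,x)$-derivative of*
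$$
\mathbb F^a-\nabla(\Pi^{\rm mod}+\Pi^a),
$$
*including the one of order zero, is $O(\beta K^{o(1)})$ for $-T\le s\le0$ and $|x|\le T^2$. Then, for large $k$, (L1) and (L2) hold for some $a$.*

*Proof.* Condition (L1) holds for every $a$, by (3). Apply Lemma 2(i) up to $s=-2$, and then smooth dependence of the flow on the force over $[-2,0]$. This gives
$$
\Sigma^a|_{s=0}=-\psi(p)+\dot\Sigma^a+O\big((\beta+|a|^2)K^{o(1)}\big)\quad\text{in }C^{M+2}
$$
near the base points.

In the variable $r$, equation (4) has a factor $U^{-1}$, and Newton's equation has a factor $U^{-2}$. So the $M$-jet of $\Sigma(r/U,z^+,v)-y^+$ differs from that of $\Sigma(0,re_1,v)$ by $O(K^{o(1)}/U)=O(\beta)$. Also $p_j=O(\beta)$.

The vector $\Phi(a)$ of defects in (L2) is therefore continuous and satisfies $\Phi(a)=a+O(\beta K^{o(1)})$. Apply Brouwer's theorem to $a\mapsto a-\Phi(a)$ on the ball $|a|\le\beta^{1/2}$. ∎

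### 3.3. Geometry of a lens

At the $j$-th base point put $n_j=(1,-\nabla_z\Sigma)$ and $\mathsf A_jz=(z\cdot\nabla_z)\nabla_v\Sigma$. By (L2), $\nabla_v\Sigma$ and $\nabla_v^2\Sigma$ vanish there, and so do the derivatives of $\Sigma$ and $\nabla_v\Sigma$ along $\partial_s+U\partial_{z_1}$. Comparing with (4) and its $v$-gradient gives
$$
n_j=\Big(1,\frac{\beta j_1}{U-j_1},-\beta^2j_2,\dots,-\beta^{d-1}j_{d-1}\Big),\qquad \mathsf A_j(j-Ue_1)=n_j. \tag{6}
$$
Consider the $(p,\zeta_\perp)$ rows of $\mathsf A_j$ in the basis formed by $j-Ue_1$ and the $z_\perp$ directions. The first entry is $1$, and its Schur complement has symmetric part $\beta(\mathrm{Id}+o(1))$. Hence
$$
|z|\lesssim|\mathsf A_jz|. \tag{7}
$$

Write $\hat x=(\hat y,\hat z)=x-x^+(s)$ and $\hat p=p-p_j$. Where $|s|+|z|+|v-v_j|\lesssim\tau^{1/N}$, condition (L2) and the choice of $M$ give
$$
\Sigma-y^+=-\psi(\hat p)+\hat z\cdot D(s,z,v)+O(k^{-2}). \tag{8}
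$$
This expansion may be differentiated twice in $v$. The function $D$ is tame and equals $\nabla_z\Sigma$ when $\hat z=0$.

Let $\omega_j$ be the label of the base point. Let $\Gamma_j(s)$ be the curve $\{\theta=0,\ \omega=\omega_j,\ |p|\le1/2\}$ at time $s$.

**Lemma 4.** *(a) If $-2\le s\le-\Lambda\tau$, $|\theta|\le\ell$ and $|\omega-\omega_j|\lesssim\ell$, then $\Sigma_p\le-\tau/4$.*

*Now let $|s|\le\Lambda\tau$, and let $(x,v)$ be at distance $\lesssim\tau$ from $\Gamma_j(0)$.*

*(b) If $|y|\lesssim\tau$ or $|\Sigma_p|\lesssim\tau$, then $|z|+|v-v_j|\lesssim\tau^{1/N}$, so (8) applies.*

*(c) If $|y-\Sigma|+|\nabla_v\Sigma|+|\Sigma_{pp}|\lesssim k^{-2c}$, then $|\hat x|\lesssim k^{-2c}$.*

*Proof.* By Lemma 2(i), $\Gamma_j(s)$ is parametrized by $p$, with $(z,\zeta)$ nearly constant in $C^{N+1}$. The labels $\theta$ and $\omega$ Poisson-commute, and the flow is symplectic. So $\Gamma_j(s)$ is tangent to the Hamiltonian field of $y-\Sigma$, which means that $dx/dp=\nabla_v\Sigma$ along it.

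On $\Gamma_j(0)$, condition (L2) gives $dz/dp=O(|z|+|\hat p|^M)$ as $\hat p\to0$. Thus $z$ and $\Sigma_p+\psi'(\hat p)$ vanish to order at least $M$ at $\hat p=0$. The latter function is also $o(1)$ in $C^{N-1}$. Therefore, on all of $\Gamma_j(0)$,
$$
\Sigma_p=-(1+o(1))\psi'(\hat p)\le0,\qquad y=-(1+o(1))\psi(\hat p).
$$
This proves (b).

By (4) and Lemma 2(i), the $s$-derivative of $\Sigma_p|_{\Gamma_j(s)}$ at fixed $p$ is $1+o(1)$. So $\Sigma_p\le s/2$ on $\Gamma_j(s)$. Since $\ell=\tau^2$, this gives (a).

For (c), use (b). The second $p$-derivative of (8) gives $|\hat p|^{N-2}\lesssim k^{-2c}+|\hat z|$. The $v$-gradient of (8), together with (7), gives
$$
|\hat z|\lesssim k^{-2c}+|\hat p|^{N-1}+\tau^{1/N}|\hat z|\lesssim k^{-2c}+\tau^{1/N}|\hat z|.
$$
Hence $|\hat z|\lesssim k^{-2c}$, and (8) gives the same bound for $\hat y$. ∎

## 4. A packet that produces a prescribed field

Let $I=[-\tau,0]$. In physical variables put
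$$
W(t,x)=k^{-c}+\big\langle k^c(x-X^+(t))\big\rangle^{-3/2}.
$$
Since $3/2<d$, we have $\mathcal MW\le CW$.

**Proposition 5.** *Let $E$ be a lens. Let $\Pi_j(\tilde s,Y)$, $j\in\mathcal G$, be tame and supported in $-T^++1\le\tilde s\le-1$, $|Y|\lesssim1$. There is a smooth function $g$, transported by the flow of $E$ on $[t_\flat,0]$, with the following properties in physical variables.*

**(P1)** *$g(t)$ is supported within $o(1/L)$ of $(0,V)$. Also $|\nabla^mg|\lesssim\delta k^m$ and $|\nabla^mg(t_\flat)|\lesssim\delta k^{6\varepsilon m}$.*

**(P2)** *For $t\le-\tau$, $\rho[g]$ is negligible and $\|\nabla_vg\|_{L^\infty_xL^{q_0}_v}\le k^{-b/2}$.*

**(P3)** *There are sets $S_t$, transported by the flow, with two properties for $t\in I$. First, $|\nabla^mg|\lesssim\delta k^{m-c}$ for $m\ge1$ at distance at least $k^{-1/2}$ from $S_t$. Second,*
$$
\big|\{v:\operatorname{dist}((x,v),S_t)\le k^{-1/3}\}\big|\lesssim W(t,x).
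$$

**(P4)** *On $I$, $|E[g]|\lesssim k^{-1+3/N}W$. For $-\tau\le t\le-T^+\ell$, $|E[g]|\lesssim k^{-1+3/N-c}$.*

**(P5)** *For $-T^+\le\tilde s\le0$ and $|\tilde x|\le(T^+)^2$,*
$$
k\ell^2E[g]\big(\ell\tilde s,X^+(\ell\tilde s)+\tilde x/k\big)=\nabla_{\tilde x}\sum_j\Pi_j(\tilde s,n_j\cdot\tilde x)+\tilde O(\eta).
$$

*Proof.* **Definition of $g$.** Since $N$ is odd, $\int e^{i\xi\sigma^N}d\sigma=C_N|\xi|^{-1/N}$ with $C_N>0$. Put
$$
H_j=c_1^{-1}|n_j|^{2-b}|\partial_Y|^{2-b}\big(1-\chi(|\partial_Y|/\eta)\big)\Pi_j,\qquad G_j=C_N^{-1}|\partial_Y|^{1/N}H_j .
$$
Then
$$
\int G_j(\tilde s,Y+\sigma^N)\,d\sigma=H_j(\tilde s,Y). \tag{9}
$$
Since $2-b\ge1$, a dyadic decomposition shows that $G_j$ and its derivatives are $\lesssim\langle Y\rangle^{-2}$. The $l$-th decaying antiderivative of $G_j$ in $Y$ is $\eta^{-l}$ times a tame function.

In the second chart, consider the map
$$
(r,z_\perp,\zeta-j)\mapsto\omega\big(s=r/U,\ \theta=0,\ z=z^+(s)+(0,z_\perp),\ p=p_j,\ \zeta\big). \tag{10}
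$$
It is tame, sends $0$ to $\omega_j$, and has differential $\mathrm{Id}+o(1)$ there. Let $(r_j,\nu_j)(\omega)\in\mathbb R\times\mathbb R^{2d-3}$ be the inverse of its affine approximation at $0$.

Let $\kappa_j=(k/K)\Sigma_\theta$, evaluated at the base point. By Lemma 2, $|\kappa_j|=\ell^{-3}k^{o(1)}$. Define
$$
g=\delta_0\,\chi(y_\flat)\,\chi(\theta/\ell^2)\sum_jG_j\Big(\frac{r_j(\omega)}{\ell\Lambda U},\kappa_j\theta\Big)\chi\Big(\frac{\nu_j(\omega)}\ell\Big), \tag{11}
$$
where $\delta_0$ is determined by
$$
\delta_0\,(\Lambda/K)^d\,(NK/k)^{1/N}\,\ell^{d-1}\int_{\mathbb R^{d-1}}\chi=\ell^{-2}k^{-b}. \tag{12}
$$
Then $\delta_0\le\delta$. On the support of the $j$-th term, $|\omega-\omega_j|\lesssim\ell$. For $s\ge-2$, call $\chi(5p)g$ the *central part* of $g$, and the rest the *outer part*.

**Proof of (P1).** The support statement follows from $\Lambda\in[T^2,K^{1/2}]$ and the bounds on $X$. Each derivative of $g$ in chart coordinates costs a factor $\lesssim\ell^{-3}$. Since $\log|J|$ is tame,
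$$
|\nabla^mg|\lesssim\delta\,(\ell^{-3}/|J|)^m. \tag{13}
$$
We have $\ell^{-3}e^T=k$, and $J=1$ at $s=-T$. This gives (P1).

**Proof of (P2).** Integrate by parts in $\int g\,dp$ with the field $\mathcal V=(\partial_p\theta)^{-1}\partial_p$, which satisfies $\mathcal V\theta=1$. Its transpose is $-\mathcal V+\mathcal V\log|\partial_p\theta|$.

In the first chart, $\partial_p\theta=1/P_\theta$ and $\mathcal V=\partial_\theta$. In the second chart, $\partial_p\theta=-\Sigma_p/\Sigma_\theta$ and $\mathcal V=\partial_\theta-(\Sigma_\theta/\Sigma_p)\partial_p$. There $|\Sigma_p|\ge\tau/4$ by Lemma 4(a), while $|\Sigma_\theta|\le Ce^{-T}$. So in both charts $\mathcal V^l\log|\partial_p\theta|\lesssim1$ for $l\ge1$.

Each integration of $G_j$ gains $\ell^3/\eta$, and each derivative of the amplitude costs $\ell^{-2}$, up to factors $k^{o(1)}$. Hence $\rho[g]=O(k^{-l})$ for every $l$. Interpolation with (P1) shows that $\rho[g]$ is negligible. The same argument shows that the density of the outer part is negligible on $I$ as well.

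Now integrate (13) with $m=1$, changing variables from $p$ to $\theta$. The multiplicity is bounded, because $\partial_p^N\Sigma\ne0$. This gives $\|\nabla_vg\|_{L^1_v}\lesssim\delta\ell^{-3}\tau^{-1}$. Interpolation with $|\nabla g|\lesssim\delta k$ proves (P2).

**Proof of (P3).** Let
$$
S_t=\bigcup_j\{\theta=0,\ |y_\flat|\le3,\ |\omega-\omega_j|\le\tau\}.
$$
A point of $\operatorname{supp}g$ is at distance $\lesssim|J|$ from $S_t$. So (13) gives the derivative bound.

For the volume bound, the portion of $S_t$ in the first chart contributes $\lesssim k^{-1/3}$. In the second chart it suffices to consider $|x-X^+(t)|\ge k^{-c}$ in physical variables. On the set in question $|y-\Sigma|\lesssim k^{-1/3}$, so Lemma 4(c) gives $|\nabla_v\Sigma|+|\Sigma_{pp}|\ge k^{-2c}$.

Split each coordinate line in $v$ into $\lesssim k^{2c}$ intervals on which these derivatives vary by less than $k^{-2c}/(4d)$. On an interval where the first or second derivative along the line is at least $k^{-2c}/(4d)$, the sublevel set has length $\lesssim(k^{-1/3+2c})^{1/2}$. The total volume is therefore $\lesssim k^{-1/6+3c}\le k^{-c}$.

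**Localization near $X^+$.** Take $t\in I$ and a point in the support of the $j$-th central term with $|\hat x|\lesssim k^{-c}$. Lemma 4(b) and (8) give $|\hat p|^N\lesssim k^{-c}$, so $|\hat p|\lesssim\ell^2$. Thus $\omega$ is within $\tilde O(\ell^2)$ of the value of (10) at $(r,0,\zeta-j)$. It follows that $|r|+|\zeta-j|\lesssim\ell$, and that
$$
(r_j,\nu_j)(\omega)=(r,0,\zeta-j)+\tilde O(\ell^2). \tag{14}
$$
The first argument of $G_j$ in (11) is therefore $t/\ell+\tilde O(\ell)$. In particular, no such point exists when $t\le-T^+\ell$.

**Proof of (P4).** The central part is supported within $\tilde O(e^{-T})$ of $S_t$. By the volume bound, $|\rho[g]|\lesssim\delta W$ on $I$. By the preceding paragraph, $|\rho[g]|\lesssim\delta k^{-c}$ when $-\tau\le t\le-T^+\ell$.

The Fourier transform of $\rho[g]$ is $O(k^{-l})$ for every $l$ when $|\xi|\le k\eta^2$. To see this for the central part, integrate by parts in $\theta$ at fixed $(z,v)$. A $\theta$-derivative of $e^{-i\xi\cdot x}$ costs $\lesssim\eta^2\ell^{-3}$, so each step gains $\tilde O(\eta)$.

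Frequencies above $k^2$ are negligible by (P1). Summing (2) over the remaining frequencies proves (P4), since $\delta(k\eta^2)^{b-1}\le k^{-1+3/N}$.

**Proof of (P5).** Let $\tilde x=(k/K)\hat x$ satisfy $|\tilde x|\le\eta^{-4}$, and put $\sigma=(k/(NK))^{1/N}\hat p$. By (8) and the tameness of $\log|\Sigma_\theta|$,
$$
\kappa_j\theta=n_j\cdot\tilde x+\sigma^N+\tilde O\big(\ell(1+|\tilde x|+|\sigma|^N)\big).
$$
Insert this and (14) into (11), and integrate in $v$. The decay of $G_j$ and its derivatives bounds the resulting errors by $\tilde O(\ell\eta^{-7})$, relative to the prefactor (12). The cutoff $\chi(\theta/\ell^2)$ removes a tail of relative size $\tilde O(\ell)$. So (9) gives
$$
\rho[g]=\varrho+\tilde O(\tau\ell^{-2}k^{-b}),\qquad \varrho:=\ell^{-2}k^{-b}\sum_jH_j(\tilde s,n_j\cdot\tilde x).
$$

Apply the symbol of $\mathcal R$ to these one-dimensional profiles. The definition of $H_j$ gives
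$$
k\ell^2\mathcal R\varrho=\nabla_{\tilde x}\sum_j\Pi_j(\tilde s,n_j\cdot\tilde x)+\tilde O(\eta).
$$
Only frequencies between $k\eta^2/4$ and $k^2$ matter in $\rho[g]-\varrho$. The corresponding kernel of $\mathcal R$ has $L^1$ norm $\lesssim k^{b-1}\eta^{-2}$, and its tail outside $|\tilde x|\le\eta^{-3}$ is negligible. Hence $k\ell^2\mathcal R(\rho[g]-\varrho)=\tilde O(\tau\eta^{-2})$ for $|\tilde x|\le(T^+)^2$. This proves (P5). ∎

## 5. Nonlinear estimates

For a solution $f$, let
$$
\mathcal L_f\varphi=(\partial_t+v\cdot\nabla_x+E[f]\cdot\nabla_v)\varphi+E[\varphi]\cdot\nabla_vf .
$$
The *stability constant* of $f$ is the least $S$ such that
$$
\sup_{t\in I'}\|\varphi(t)\|_{q_0}\le S\Big(\|\varphi(t')\|_{q_0}+\int_{I'}\|\mathcal L_f\varphi\|_{q_0}\,dt\Big)
$$
for all subintervals $I'$, all $t'\in I'$, and all smooth $\varphi$ supported in $B_R$.

A *state of level* $(k,\varepsilon)$ is a smooth solution $f$ on $[-t_0,0]$, with $|t_\flat|\le t_0\le1$, whose field is a lens and which satisfies:

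- **(S0)** $f\ge0$ and $\operatorname{supp}f(t)\subset B_{R-2/L}$.
- **(S1)** $\|f(t)\|_{H^m}\le e^{\mathsf B_m(\varepsilon)L}$ for all $m$. The constants $\mathsf B_m(\varepsilon)$ are fixed in Section 6.
- **(S2)** $\|\nabla E[f](t)\|_\infty\le L$ for $t\le t_\flat$.
- **(S3)** $\int|\nabla E[f]|\,dt\le L$ along each trajectory in $\operatorname{supp}\nabla f$.
- **(S4)** The stability constant is at most $e^L$.
- **(S5)** For $t\ge t_\flat$, $f$ equals a constant at least $2/L$ on the ball of radius $4/L$ about $(0,V)$.

Condition (S5) is what allows strong stretching near $X(t)$ without disturbing the solution.

**Proposition 6.** *Let $\bar f$ be a state, and let $g$ be given by Proposition 5. The solution with $f(t_\flat)=\bar f(t_\flat)+g(t_\flat)$ is nonnegative and exists on $[-t_0,-\tau]$. Moreover:*

*(a) On $[-t_0,t_\flat]$, $\|f-\bar f\|_{C^{m_\varepsilon}}\le k^{-b/10}$, where $m_\varepsilon=\lfloor b/(50\varepsilon)\rfloor$.*

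*(b) On $[t_\flat,-\tau]$, $f-\bar f-g$ is negligible, and $\operatorname{supp}\nabla f$ lies within $1/k$ of $\operatorname{supp}\nabla\bar f\cup\operatorname{supp}g$.*

*Proof.* Nonnegativity follows from (S5) and (P1).

(a) Let $\varphi=f-\bar f$, and bootstrap $\|\varphi\|_{C^3}\le k^{-b/10}$ backwards in time. By (S2), the flow of $f$ has Lipschitz constant $\lesssim1$ and is within $\tilde O(k^{-b/10})$ of the flow of $\bar f$.

By (P1), $\|g(t_\flat)\|_{H^{4m_\varepsilon}}\lesssim k^{-b/4}$. Lemma 1 therefore gives $\|\varphi\|_{H^{4m_\varepsilon}}\lesssim1$. Since $\mathcal L_{\bar f}\varphi=-E[\varphi]\cdot\nabla_v\varphi$, condition (S4) gives $\|\varphi\|_{q_0}\lesssim k^{-b/4}$. Interpolation yields $\|\varphi\|_{C^{m_\varepsilon}}\lesssim k^{-b/8}$, which closes the bootstrap.

(b) The linearized flow of $E[\bar f]$ is bounded by a fixed power of $k$ on $\operatorname{supp}\nabla\bar f$, by (S3). The same holds on $\operatorname{supp}g$, by (L1) and Gronwall's inequality in lens variables.

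Let $\varphi=f-\bar f-g$, and bootstrap $\|\varphi\|_{C^3}\le k^{-l}$ with $l$ large and fixed. Then the trajectories of $f$ starting in these two sets stay within $1/k$ of those of $\bar f$, and their linearized flow is still polynomially bounded. By Lemma 1, each $H^m$ norm of $f$ is polynomially bounded in $k$.

We have
$$
\mathcal L_{\bar f}\varphi=-E[\varphi]\cdot\nabla_v(g+\varphi)-E[g]\cdot\nabla_vf,\qquad\varphi(t_\flat)=0 .
$$
By (P2), the first term has $L^{q_0}$ norm at most $Ck^{-b/2}\|\varphi\|_{q_0}$, and the second is negligible. So (S4) gives $\|\varphi\|_{q_0}=O(k^{-l'})$ for every $l'$. By interpolation $\varphi$ is negligible, which closes the bootstrap. ∎

On $I$ the field of the packet is no longer negligible.

**Proposition 7.** *Let $g$ be given by Proposition 5. Let $\bar f$ be a tame solution on $I$ satisfying (S0) and (S5) there, whose field agrees with the lens on $I$. Suppose that the datum $f(-\tau)$ satisfies the conclusions of Proposition 6(b). Then $f$ exists on $I$, and:*

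**(W1)** *$\|E[f]-E[\bar f]-E[g]\|_\infty\le k^{-1-c/2}$.*

**(W2)** *$|f-\bar f|\lesssim\delta$, $|\nabla f|\lesssim\delta k$, and $|\partial^m_{t,x,v}f|+|\partial^m_{t,x}E[f]|\lesssim k^m$.*

**(W3)** *$\int_I|\nabla E[f]|\,dt\le1$ along trajectories in $\operatorname{supp}\nabla f$. These trajectories avoid the ball of radius $1/(4L)$ about $(0,V^+)$.*

**(W4)** *The stability constant of $f$ on $I$ is at most $k^2$.*

*Proof.* Write $E=E[f]$, $e=E-E[\bar f]$ and $D_t=\partial_t+v\cdot\nabla_x+E\cdot\nabla_v$. Call a trajectory of $E$ *admissible* if at time $-\tau$ it lies in $B_{2R}$, at distance at least $1/(3L)$ from $(0,V^+)$. We bootstrap the bounds
$$
\|f\|_{C^3}\le k^4,\qquad\|e\|_\infty\le k^{-1/2},\qquad\int|\nabla E|\,dt\le1\ \text{ on admissible trajectories}. \tag{15}
$$

Trajectories in $B_{2R}$ move by $\tilde O(\tau)$ in phase space. By (S5) and (P1), the supports of $\nabla f$, $\nabla\bar f$ and $g$ therefore lie on admissible trajectories. The linearized flow is bounded on these trajectories. So Lemma 1 bounds each norm of $f$ by a power of $k$.

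For a function $h(t,x)$, let $\mathcal Xh=\int|h|\,dt$ along an admissible trajectory. Such a trajectory either stays at distance $\gtrsim1$ from $X^+$, or has a nearly constant relative velocity of size $\gtrsim1$. Hence
$$
\mathcal XW\lesssim k^{-c}. \tag{16}
$$
By Liouville's theorem and Hölder's inequality, we also have
$$
\|\mathcal Xh\|_q\le C\tau^{1-1/q}\|h\|_{L^q_{t,x}}. \tag{17}
$$

Let $w$ be transported by $D_t$. At time $-\tau$, set $w=1$ on the $k^{-2/5}$-neighbourhood of $S_{-\tau}$, and $w=k^{-c}$ elsewhere. The flows of $E$ and $E[\bar f]$ differ by $O(k^{-1/2})$, so (P1) and (P3) give
$$
|\nabla^mg|\lesssim\delta k^mw\quad(m\ge1),\qquad\int_{|v|\le3R}w\,dv\lesssim W. \tag{18}
$$

**Step 1: the response to a field.** Let $\nabla h_1$ and $h_2$ be supported on admissible trajectories, with
$$
|\nabla h_1|\lesssim1,\qquad |h_2|\lesssim\delta,\qquad |\nabla h_2|\lesssim\delta kw.
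$$
Suppose that $D_t\varphi=-e'\cdot\nabla_v(h_1+h_2)$ for some field $e'(t,x)$, and that $\varphi$ vanishes at one time. We claim that
$$
\|E[\varphi]\|_{L^q_{t,x}}\lesssim\|\mathcal Xe'\|_q\qquad(q=q_0,q_1). \tag{19}
$$

Split $\varphi=\varphi_1+\varphi_2$ according to the two sources. Since $|\varphi_1|\lesssim\mathcal Xe'$, the first part satisfies (19).

For the second part, $|\varphi_2|\lesssim\delta kw\,\mathcal Xe'$. By Hölder's inequality and (18),
$$
|\rho[\varphi_2]|^q\lesssim(\delta k)^q\,W^{q-1}\int(\mathcal Xe')^q\,dv .
$$
Integrate in $(t,x)$, integrating first along trajectories. By (16), $\|\rho[\varphi_2]\|_{L^q_{t,x}}\lesssim\delta k^{1-\gamma_q}$.

Next, test Duhamel's formula for $\varphi_2$ against a function of $x$, and move $\nabla_v$ off $h_2$. The linearized flow is bounded, so $\rho[\varphi_2]=\operatorname{div}Z$ with $|Z|\lesssim\delta\int\mathcal Xe'\,dv$. Interpolation between $L^q_x$ and $W^{-1,q}_x$ gives
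$$
\|E[\varphi_2]\|_{L^q_{t,x}}\lesssim\delta k^{b(1-\gamma_q)}\|\mathcal Xe'\|_q .
$$
The prefactor is $k^{2/N-b\gamma_q}\le1$. This proves (19).

**Step 2: the field.** Let $\varphi=f-\bar f-g$. It has negligible initial data and satisfies
$$
D_t\varphi=-e\cdot\nabla_v(\bar f+g),\qquad e=E[g]+E[\varphi].
$$
By (P4) and (16), $\mathcal XE[g]\lesssim k^{-1+3/N-c}$. Apply (19), and absorb the contribution of $E[\varphi]$ using (17). This gives
$$
\|E[\varphi]\|_{L^{q_1}_{t,x}}\lesssim k^{-1+3/N-c}.
$$

By (15), $E[\varphi]$ is $k^5$-Lipschitz in $(t,x)$. It is also initially negligible. If it exceeded $k^{-1-c/2}$ somewhere, it would exceed half that value on a set of measure $k^{-7(d+1)}$. Its $L^{q_1}$ norm would then be at least $\frac12k^{-1-3c/4}$, a contradiction.

This proves (W1) and improves the second bound in (15). It also gives $|\varphi|\lesssim\delta k\,\mathcal Xe+k^{-2}\lesssim\delta$.

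**Step 3: derivatives.** For $m\ge1$ let
$$
A_m=\sup\frac{|\nabla^mf|}{k^{m-1}(1+\delta kw)} .
$$
At time $-\tau$ these ratios are $\lesssim1$, by (18). Also $A_1\lesssim1$, by (15).

Estimate $\nabla^me$ at frequencies below $k$ using (W1) and (P4). At higher frequencies use (2) and (18). The polynomial bounds on $f$ leave only logarithmically many frequencies to sum. We obtain
$$
|\nabla^mE|\lesssim(1+A_m)\,k^{m-1}\,(1+k^{3/N}W).
$$
By (16), $\mathcal X\nabla^mE\lesssim\tau(1+A_m)k^{m-1}$. For $m=1$ this improves the third bound in (15).

For $m\ge2$, differentiate the equation and integrate along trajectories. This gives
$$
A_m\lesssim1+\tau\sum_{l=2}^m(1+A_l)A_{m+1-l}.
$$
By induction $A_m\lesssim1$, which improves the first bound in (15). The bootstrap is now closed. Time derivatives are estimated from the equation, and (W2) and (W3) follow.

**Step 4: stability.** Write $f=h_1+h_2$, where $h_2$ is the transport of $g(-\tau)$ by $D_t$. These functions satisfy the hypotheses of Step 1.

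Given $\varphi$ and $t'$, let $\varphi_0$ solve $D_t\varphi_0=\mathcal L_f\varphi$ with $\varphi_0(t')=\varphi(t')$. Apply (19) and (17) to $\varphi-\varphi_0$, with $e'=E[\varphi]$. After absorption,
$$
\|E[\varphi]\|_{L^{q_0}_{t,x}}\le C\sup_t\|\varphi_0\|_{q_0}.
$$
Since $|\nabla f|\lesssim k$, Duhamel's formula gives (W4). ∎

## 6. Iteration

**Proposition 8.** *The constants $\mathsf B_m(\varepsilon)$ can be chosen so that the following holds for $k\ge k_0(\varepsilon)$. For every state $\bar f$ of level $(k,\varepsilon)$ and each $\varepsilon^+\in\{\varepsilon,\varepsilon/2\}$, there is a state $f$ of level $(k^+,\varepsilon^+)$ on the same interval, satisfying the conclusions of Propositions 6 and 7.*

*Proof.* **Realizing the controls.** Write $n_j=(1,\bar n_j)$. By (6), $\bar n_0=0$, and the other $\bar n_j$ form a product grid. This grid has at least $M^++2$ points on each axis, with spacing at least $K^{-2}$.

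Apply Lagrange interpolation to $(y+\bar n\cdot z)^l$ in the variable $\bar n$. It expresses each monomial in $x$ of degree $l\le M^++1$ as a combination of the powers $(n_j\cdot x)^l$, $j\ne0$, with coefficients at most $K^{C_\varepsilon}$.

For $j\ne0$, the components of $\bar n_j$ have widely separated sizes. Hence $|\bar n_j\cdot(j'-j'')|\ge K^{-2}$ for distinct $j',j''\in\mathcal G^+$.

Expand each polynomial $Q^a_{j'}$ of the next level in powers of $Y_{jj'}=n_j\cdot(\tilde x-(0,\tilde sj'))$. Multiply each power by $\chi(K^3Y_{jj'})$. The product has the same jet at $(0,\tilde sj')$ and vanishes near the other points $(0,\tilde sj'')$. Summing, we obtain a control for the next level of the form
$$
\Pi^a=\sum_{j\ne0}\Pi_j^a(\tilde s,n_j\cdot\tilde x).
$$
Let $\Pi_0$ be the model potential $\Pi^{\rm mod}$ of the next level.

**The new lens.** For $|a|\le\eta^{1/2}$, Propositions 5–7 give solutions $f^a$ on $[-t_0,0]$ that depend continuously on $a$. Use the curve $X^+$, and set $\Lambda^+=1/\ell$ and $\beta^+=\eta$. The coefficients of $X^+$ are at most $e^{C_\varepsilon L}\le L^+$.

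By (P5), (W1) and the tameness of $E[\bar f]$, the new rescaled force equals $\nabla(\Pi_0+\Pi^a)+\tilde O(\eta)$. The new variable $r$ is $kt/L^+$. So (W2) shows that every derivative of this error in $(r,\tilde x)$ is $\lesssim k$. By interpolation, every such derivative is $\tilde O(\eta)$. Lemma 3, applied at the next level, provides a value of $a$ for which (L1) and (L2) hold. Let $f=f^a$.

**The conditions (S0)–(S5).**

*(S0).* The comparisons of trajectories in Section 5 show that $\operatorname{supp}\nabla f$ lies in $B_{R-1/L}$. The support of $f$ is contained in the convex hull of this set.

*(S5).* This follows from (W2) and (W3).

*(S2) and (S3).* For $t\le-\tau$, Proposition 6 and (P2) give
$$
\|\nabla(E[f]-E[\bar f])\|_\infty\le Ck^{-b/10}. \tag{20}
$$
For $-\tau\le t\le t_\flat^+=-T^+\ell$, (P4) and (W1) give $|E[f]-E[\bar f]|\lesssim k^{-1-c/2}$. Interpolation with (W2) then bounds the gradient of this difference by $1$. Since $\|\nabla E[\bar f]\|_\infty\le e^{CL}=o(L^+)$, we obtain (S2). Together with (W3), we obtain (S3).

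*(S4).* On $[-t_0,-\tau]$ we have $\|\nabla_vf\|_{L^\infty_xL^{q_0}_v}\le e^{CL}$. Gronwall's inequality bounds the stability constant there by $\exp(Ce^{CL})=e^{o(L^+)}$. Combine this with (W4).

*(S1).* Formula (11) gives $\|g(t_\flat)\|_{H^m}\le k^{C_{m,\varepsilon}}$, with $C_{m,\varepsilon}$ independent of the sequence $\mathsf B$. Lemma 1, with $A=e^{L^++1}$, gives
$$
\|f(t)\|_{H^m}\le e^{C_m(L^++1)}\big(1+e^{\mathsf B_m(\varepsilon)L}+k^{C_{m,\varepsilon}}\big).
$$
We have $L\le L^+/2$ and $\log k\le L^+$. So the right side is at most $e^{\mathsf B_m(\varepsilon)L^+}$ once $\mathsf B_m(\varepsilon)$ exceeds a constant depending only on $m$ and $\varepsilon$. Any such choice with $\mathsf B_m(\varepsilon/2)\ge\mathsf B_m(\varepsilon)$ gives (S1). ∎

### Proof of the Theorem

**The first state.** Decrease $R$ slightly. Add to $f_{\rm in}$ a small smooth bump outside its support. We may then assume that $f_{\rm in}$ is a positive constant near some point $(0,V)\in B_R$.

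Let $\bar f$ be the local solution with $\bar f(0)=f_{\rm in}$. Fix $\varepsilon=\varepsilon_1$, and let $X$ be the degree $M$ Taylor polynomial of the trajectory through $(0,V)$. For large $k$ take $\Lambda=K^{1/2}$ and $\beta=K^{-1/(4d)}$. Let $\Pi^a$ be the control obtained by cutting off each $Q_j^a$ near $(0,sj)$.

The auxiliary fields
$$
E[\bar f](t,x)+\Lambda^2K^{-1}\big(\nabla(\Pi^{\rm mod}+\Pi^a)\big)\big(\Lambda t,K(x-X(t))\big)
$$
satisfy the hypotheses of Lemma 3, so one of them is a lens. This lens coincides with $E[\bar f]$ for $t\ge-1/\Lambda$, and in particular on $I$.

Construct $g$ with this lens, and solve (1) on $I$ with datum $\bar f(-\tau)+g(-\tau)$. Proposition 7 applies. The proof of Proposition 8, restricted to $I$, then yields a state $f_1$ of level $(k_1,\varepsilon_1)$ on $[-t_0,0]$, where $k_1=k^+$ and $t_0=\tau$. For (S1), the $H^m$ norms of the datum are bounded by powers of $k$ that do not involve $\mathsf B$, and we choose $\mathsf B_m(\varepsilon_1)$ accordingly.

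The auxiliary field serves only to define the datum, so $f_1$ solves the unforced equation (1). By (W2) and $2/N<b-\alpha$, we have $\sup_t\|f_1(t)-f_{\rm in}\|_{C^\alpha}\to0$ as $k\to\infty$.

**The limit.** Apply Proposition 8 repeatedly, with $k_{n+1}=k_n^+$. Set $\varepsilon_{n+1}=\varepsilon_n/2$ if $k_{n+1}\ge k_0(\varepsilon_n/2)$, and $\varepsilon_{n+1}=\varepsilon_n$ otherwise. This gives states $f_n$ with $\varepsilon_n\to0$.

By Proposition 6, (P1) and (W2), after enlarging $k_0(\varepsilon)$ if necessary, there is a fixed $\gamma>0$ such that
$$
\sup_t\|f_{n+1}-f_n\|_{C^\alpha}\le k_n^{-\gamma}.
$$
So $f_n$ converges to a function $f\ge0$ supported in $\overline{B_R}$. By taking $k$ large, we make $f$ as close to $f_{\rm in}$ as we wish in $L^\infty_tC^\alpha$.

Fix $t'<0$. For large $n$, Proposition 6(a) applies on $[-t_0,t']$, and $m_{\varepsilon_n}\to\infty$. The convergence therefore holds in every $C^m$ on $[-t_0,t']$. Thus $f$ is a smooth solution on $[-t_0,0)$, and $f(-t_0)\in C_c^\infty$.

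**Blow-up.** Let $t_n=-4/\Lambda_n$, so that $t_n\to0$. Since $F_y(-4,0)=1$, condition (L1) gives
$$
|\nabla E[f_n](t_n,X_n(t_n))|\ge\tfrac34\Lambda_n^2.
$$
We have $t_n\le-\tau_l$ for all $l\ge n$. By (20), the later steps change this gradient by a bounded amount. Hence $t_n^2\|\nabla E[f](t_n)\|_\infty\ge8$ for large $n$.

Finally, suppose that $\nabla f$ stayed bounded. For large $m$ we have the standard inequalities
$$
\frac d{dt}\|f\|_{H^m}\le C\big(1+\|\nabla E\|_\infty+\|\nabla f\|_\infty\big)\|f\|_{H^m},
$$
$$
\|\nabla E\|_\infty\le C\big(1+\|\nabla f\|_\infty\big)\log\big(2+\|f\|_{H^m}\big).
$$
Together they would bound $\nabla E$ up to $t=0$, a contradiction. Translating time by $T_*=t_0$ completes the proof. ∎

## References

1. A. V. Bobylev, P. Dukes, R. Illner, H. D. Victory, *On Vlasov–Manev equations I, II*, J. Stat. Phys. 88 (1997) and 91 (1998).
2. Y.-P. Choi, I.-J. Jeong, *Well-posedness and singularity formation for Vlasov–Riesz system*, arXiv:2201.12988.
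3. D. Córdoba, L. Martínez-Zoroa, *Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source*, preprint (2024).
4. OpenAI, *Finite time blowup for the Euler equation*, preprint (2026). See also F. Zheng, arXiv:2610.02509; M. Dai, arXiv:2610.06712; L. Alpöge, T. Buckmaster, M. P. Coiculescu, arXiv:2611.26772.
5. W. Huang, H. Kwon, *Scattering of the Vlasov–Riesz system in three dimensions*, preprint (2024).
6. E. Katriadakis, *Global well-posedness for the four-dimensional repulsive Vlasov–Poisson system and for Vlasov–Riesz equations*, arXiv:2609.09512.
7. M. Lemou, F. Méhats, C. Rigault, *Stable ground states and self-similar blow-up solutions for the gravitational Vlasov–Manev system*, SIAM J. Math. Anal. 44 (2012).
8. P.-L. Lions, B. Perthame, *Propagation of moments and regularity for the 3-dimensional Vlasov–Poisson system*, Invent. Math. 105 (1991).
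9. K. Pfaffelmoser, *Global classical solutions of the Vlasov–Poisson system in three dimensions for general initial data*, J. Differential Equations 95 (1992).
10. G. Rein, *Flat steady states in stellar dynamics: existence and stability*, arXiv:math-ph/9810013.
11. S. Ukai, T. Okabe, *On classical solutions in the large in time of two-dimensional Vlasov's equation*, Osaka J. Math. 15 (1978).
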